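\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\sx}{\mathsf x}
\newcommand{\bn}{\mathbf n}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Jac}{Jac}

\title[Rough domain metrics and Dehn functions]{Minimizing Harmonic Maps with Rough Domain Metric and the Dehn Function of the Target}
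\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In 2015, Cheng proved a compactness theorem for energy-minimizing maps from an $n$-ball with an $L^\infty$ metric into a closed manifold $N$. He deduced that the singular set has dimension at most $n-2-\ep$ when the normalized energy is bounded at all scales. We determine the fundamental groups for which this hypothesis can be dropped. If the Dehn function of $\pi_1(N)$ is at most quadratic, the dimension bound holds for all minimizers, and compactness needs only an $L^1$ bound on the gradients. Otherwise, for a suitable smooth metric on $N$, some minimizer has a singular set of dimension exactly $n-2$.
\end{abstract}
\maketitle

\section{Introduction and Statement of Main Results}

Throughout, $N$ is a closed connected manifold and $B$ is the open unit ball of $\RR^n$, $n\ge3$. Given a smooth metric on $N$ and a measurable field of symmetric matrices with $\Lambda^{-1}\le a\le\Lambda$, put
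\[
E_a(u,A)=\int_A a^{ij}\,\partial_iu\cdot\partial_ju .
\]
This is the Dirichlet energy of the $L^\infty$ metric $(\det a)^{1/(n-2)}a^{-1}$. As in \cite{cheng}, $\fM_\Lambda$ consists of the maps $u\in W^{1,2}(B;N)$ that minimize some such $E_a$ under compactly supported changes. The singular set $\sing u$ is the set of points near which $u$ is not H\"older continuous.

The Dehn function $\delta(k)$ of a finite presentation is the least number of relators that suffices to reduce any trivial word of length at most $k$. We call a group \emph{quadratic} if $\delta(k)=O(k^2)$. By the filling theorem \cite{bt}, $\pi_1(N)$ is quadratic if and only if every contractible Lipschitz loop in $N$ of length $L$ bounds a disc of area at most $CL^2$. This property decides how large singular sets can be.

\begin{thm}\label{main}
Let $n\ge3$.
\begin{enumerate}
\item Suppose $\pi_1(N)$ is quadratic. For every metric on $N$ and every $\Lambda$ there are $p\in(2,3)$ and $C$, depending only on $n$, $\Lambda$ and the Riemannian manifold $N$, such that each $u\in\fM_\Lambda$ satisfies
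\begin{equation}\label{rh}
\Big(\fint_{B_r(x)}|\nabla u|^p\Big)^{1/p}\le C\fint_{B_{2r}(x)}|\nabla u|\qquad\text{whenever }B_{2r}(x)\subset B.
\end{equation}
Moreover $\cH^{n-p}(\sing u)=0$, and for $r<1/4$ the $r$-neighborhood of $\sing u\cap B_{1/2}$ has volume at most $Cr^p\|\nabla u\|^p_{L^1(B)}$.
\item Suppose $\pi_1(N)$ is not quadratic. Then there are a smooth metric on $N$, a number $\Lambda$ and a map $u\in\fM_\Lambda$ with
\[
\dim_{\cH}\sing u=n-2 .
\]
\end{enumerate}
\end{thm}

Part (1) covers finite, abelian, hyperbolic, CAT(0) and automatic fundamental groups. Part (2) applies already to closed Nil and Sol $3$-manifolds (see \cite{epstein}). For comparison, we recall the earlier results on $\fM_\Lambda$. Both hold for every target.

\begin{thm}[Shi \cite{shi}]\label{shi}
There is $\ep(n,\Lambda,N)>0$ such that $r^{2-n}\int_{B_r(x)}|\nabla u|^2\ge\ep$ whenever $u\in\fM_\Lambda$, $x\in\sing u$ and $B_r(x)\Subset B$. In particular $\cH^{n-2}(\sing u)=0$.
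\end{thm}

\begin{thm}[Cheng \cite{cheng}]\label{cheng}
A sequence in $\fM_\Lambda$ with locally bounded energies subconverges weakly in $W^{1,2}_{\rm loc}$ to a local minimizer of a $\Gamma$-limit of its functionals, and the energies converge on interior balls. If $u\in\fM_\Lambda$ and
\begin{equation}\label{bmo}
r^{2-n}\int_{B_r(x)}|\nabla u|^2\le E_0\qquad(x\in B_{1/2},\ r<1/4),
\end{equation}
then $\cH^{n-2-\ep}(\sing u\cap B_{1/2})=0$ for some $\ep=\ep(n,\Lambda,N,E_0)>0$.
\end{thm}

Cheng removed \eqref{bmo} for simply connected $N$ by means of the universal energy bound of Hardt, Kinderlehrer and Lin \cite{hkl}, to whom higher integrability in that setting also goes back. He left open whether \eqref{bmo} can be weakened in general. A universal energy bound fails already for $N=S^1$. Theorem \ref{main} has the following consequences for the two halves of Theorem \ref{cheng}.

\begin{coro}\label{cor}
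The group $\pi_1(N)$ is quadratic if and only if, for every metric on $N$ and every $\Lambda$, there is $\ep>0$ with $\cH^{n-2-\ep}(\sing u\cap B_{1/2})=0$ for all $u\in\fM_\Lambda$. In that case the compactness statement of Theorem \ref{cheng} holds for all sequences whose gradients are bounded in $L^1_{\rm loc}$, with weak convergence in $W^{1,p}_{\rm loc}$.
\end{coro}

Part (2) also shows that the exponent in Theorem \ref{shi} is optimal, whereas for smooth domain metrics the bound is $n-3$ \cite{su}. In our example the target metric is specially constructed, $\Lambda$ is large, and the dimension $n-2$ is reached by pieces that accumulate at $\partial B$. We do not know whether a compact part of a singular set can have dimension exactly $n-2$.

The closest example known to us is due to Jiang, Li and Yu \cite{jly}. They construct \emph{stationary} harmonic maps on a flat domain with $(n-2)$-dimensional singular sets, by placing bubbles over the gaps of a Cantor set on an axis. Our maps have a similar shape, but they must minimize, and the mechanism is different.

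Part (1) combines Luckhaus's grid construction \cite{luckhaus} with the energy filling inequality of Lytchak and Wenger \cite{lw}, who used it for two-dimensional domains. For part (2) we take a closed geodesic $\gamma$ whose filling area is much larger than its length squared. The minimizer follows $\gamma$ around an axis. The discs filling $\gamma$ are held in tubes where the coefficients are small, and these tubes pinch off along a Cantor set. The main work is to show that the loop does not drift away from $\gamma$ over infinitely many scales.

Section 2 proves part (1). In Section 3 we construct the target metric and $\gamma$, and in Section 4 the cross-section of the tubes. Section 5 produces singular sets of dimension close to $1$ in $\RR^3$. Section 6 assembles them into one map and proves Corollary \ref{cor}.

\section{The case when $\pi_1(N)$ is quadratic}

In this section $\pi_1(N)$ is quadratic, so the universal cover $\tilde N$ satisfies a quadratic isoperimetric inequality. We use two known facts. Every $W^{1,2}$ map from a cube to $N$ lifts to a $W^{1,2}$ map into $\tilde N$ \cite[Theorem 1]{bc}. Every $c\in W^{1,2}(S^1;\tilde N)$ extends to the disc with energy at most $C\int|c'|^2$ \cite[Section 1.3]{lw}.

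\begin{lemm}\label{cacc}
Let $Q_r=(-r,r)^n$ and $s=2n/(n+2)$. If $u$ minimizes $E_a$ in $Q_2$, then for $0<\delta<1/10$,
\[
\int_{Q_1}|\nabla u|^2\le C\delta\int_{Q_2}|\nabla u|^2+\frac C\delta\Big(\int_{Q_2}|\nabla u|^s\Big)^{2/s},\qquad C=C(n,\Lambda,N).
\]
\end{lemm}
\begin{proof}
Let $\tilde u$ be a lift. Integration along segments gives $q\in\tilde N$ with $\|\dist(\tilde u,q)\|_{L^1}\le C\|\nabla u\|_{L^1}$. By Sobolev's inequality, $\|\dist(\tilde u,q)\|_{L^2}\le C\|\nabla u\|_{L^s}$. Put $F=|\nabla u|^2+\delta^{-2}\dist(\tilde u,q)^2$.

Average over the translates of a cubical grid of mesh $\delta$, and then over about $1/\delta$ concentric grid cubes. This gives a grid cube $P$ with $Q_1\subset P\Subset Q_2$ such that $\tilde u$ is $W^{1,2}$ on the cells of $\partial P$, with compatible traces, and the $j$-skeleta $P^j$ of $\partial P$ satisfy
\begin{equation}\label{skel}
\sum_{j=0}^{n-1}\delta^{n-j}\int_{P^j}F\,d\cH^j\le C\delta\int_{Q_2}F .
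\end{equation}
Identify the inner $\delta$-collar of $\partial P$ with $\partial P\times[0,\delta]$. Our competitor equals $\tilde u$ on $\partial P\times\{0\}$, and equals $q$ on $\partial P\times\{\delta\}$ and on the rest of $P$ beyond the collar. Over each vertex of $\partial P$ we use a minimizing geodesic. Over an edge $e$ with ends $x_1,x_2$ we use the energy filling inequality, which gives energy at most
\[
C\Big(\delta\int_e|\nabla u|^2+\dist(\tilde u(x_1),q)^2+\dist(\tilde u(x_2),q)^2\Big).
\]
The remaining cells of the collar have dimension at least three. We fill them in order of dimension by $0$-homogeneous extension, at a cost of $C\delta$ times the boundary energy. The total energy is at most a constant times the left side of \eqref{skel}. Project to $N$ and compare with $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Lemma \ref{cacc} applies at all scales. For small $\delta$, the Gehring--Giaquinta--Modica lemma \cite[Chapter V]{giaquinta} gives \eqref{rh} with the $L^2$ mean on the right. The usual interpolation and covering argument lowers that exponent to $1$. By Theorem \ref{shi} and H\"older's inequality, $\int_{B_r(x)}|\nabla u|^p\ge cr^{n-p}$ whenever $x\in\sing u$ and $B_r(x)\Subset B$. Both assertions about $\sing u$ now follow from Vitali's covering lemma.
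\end{proof}

\section{The target metric and a stable geodesic}

From now on $\pi_1(N)$ is not quadratic, which forces $\dim N\ge3$. A \emph{loop} is a $W^{1,2}$ map $c$ from $S^1=\RR/2\pi\mathbb Z$ to $N$, and $L(c)$ is its length. A \emph{cylinder} from $c_1$ to $c_2$ is a $W^{1,2}$ map $[t_1,t_2]\times S^1\to N$ with these traces. Areas count multiplicity. A loop is joined to its constant speed reparametrizations by cylinders of zero area.

\subsection*{The metric}
In the spirit of Hedlund's examples \cite{hedlund}, we make it expensive to leave a neighborhood of a graph. Take a regular neighborhood of an embedded bouquet of circles that generates $\pi_1(N)$. It is a ball with $1$-handles. Its interior $M$ therefore carries a complete hyperbolic Schottky metric $h_M$: pair off disjoint half-spaces of hyperbolic space by isometries, reversing orientation for the twisted handles. Let $M_R$ be the closed $R$-neighborhood of the convex core. It is compact, and its preimage in hyperbolic space is convex.

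Fix a metric $h_*$ on $N$. There is a constant $C_1$, and for each $R$ a constant $C_R\ge1$, with the following properties.
\begin{itemize}
\item A path in $N$ of $h_*$-length $l$ with ends in $M_R$ is homotopic rel ends to a path in $M_R$ of $h_M$-length at most $C_1l+C_R$. The homotopy has $h_*$-area at most $C_R(l+1)$.
\item A loop of $h_*$-length $l$ is homotopic to a loop in the core of $h_M$-length at most $C_1l$. The homotopy has $h_*$-area at most $C_1l$.
\end{itemize}
To see this, cut the curve into pieces of length at most $1$ and join the cut points to a base point in the core. Then replace each of the resulting loops by a word of bounded length in fixed generators lying in the core. Only the two end pieces depend on $R$. Very short loops are simply contracted.

Since $h_M$ is conformally compact, we can fix $R$ so that $h_M\ge(4C_1)^2h_*$ on $M\setminus M_R$. Put $R'=R+2C_R$ and $U=M_{R'}$. Choose a smooth metric $h$ on $N$ with
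\[
h=h_M\ \text{ on }M_{R'+3},\qquad h\ge(4C_1)^2h_*\ \text{ on }N\setminus M_R .
\]
This is the metric of Theorem \ref{main}(2). From here on, $C$ denotes constants that depend only on these choices.

Fix a continuous $\chi:N\to[0,1]$ that vanishes on $U$ and equals $1$ outside $M_{R'+1}$. The \emph{outer area} of a cylinder $g$ is $\int\chi(g)|\partial_tg\wedge\partial_\varphi g|$. Let $d(c_1,c_2)$ be the infimum of the outer areas of cylinders from $c_1$ to $c_2$. It is a finite pseudodistance on contractible loops. Let $\cG$ consist of the constant speed closed geodesics of $M$ and the constant loops in the core.

\begin{lemm}\label{straight}
For every loop $c$ there is $\bar c\in\cG$ with $s:=L(c)-L(\bar c)\ge0$ such that:
\begin{enumerate}
\item $\int\chi(c)|c'|+d(c,\bar c)\le Cs$;
\item some cylinder from $c$ to $\bar c$ has area at most $CL(c)$;
\item if $L(c)\ge2$ and $s<1$, then $c$ lies in $U$ and is homotopic to $\bar c$ in $U$.
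\end{enumerate}
\end{lemm}
\begin{proof}
An excursion of $c$ from $M_R$ that leaves $U$ has length $\lambda\ge4C_R$. Replace it as above by a path in $M_R$ of length at most $\lambda/4+C_R\le\lambda/2$. This sweeps out area at most $C\lambda$. If $c$ misses $M_R$, replace the whole loop instead. We obtain a loop $c^\flat$ in $U$. Let $\bar c\in\cG$ be homotopic to $c^\flat$ in $M$. Sliding $c^\flat$ along perpendiculars to $\bar c$, or coning it off if $\bar c$ is constant, stays in $U$ and sweeps out area at most $L(c^\flat)$. The replaced parts have total length at most $2s$, and all three claims follow.
\end{proof}

\begin{lemm}\label{area}
Any $c_1,c_2\in\cG$ with $d(c_1,c_2)<\infty$ are joined by a Lipschitz cylinder of area at most $Cd(c_1,c_2)$. There is $d_0>0$ such that if $c_1$ is nonconstant and $d(c_1,c_2)<d_0$, then $c_2$ is a rotation of $c_1$.
\end{lemm}
\begin{proof}
Smooth maps are strongly dense in dimension two \cite{su2}, so consider a smooth cylinder $g$ with outer area $A$. Fix a smooth function $\varrho:N\to[0,1]$ that is $0$ on $M_{R'+1}$ and $1$ outside $M_{R'+2}$. By the coarea formula, $\varrho\circ g$ has a regular value $t\in(0,1)$ whose level curves have images of total length at most $CA$. The part $\{\varrho\circ g\ge t\}$ has area at most $A$.

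Each component of $\{\varrho\circ g\le t\}$ is a planar surface mapped into $M_{R'+2}$. Let $\lambda$ be the total length of its boundary loops other than $c_1,c_2$. We refill it with area at most $C\lambda$. First join these loops to their representatives in $\cG$, using area at most $\lambda$. Cap off the holes on which the map is now constant; they can be reopened at the end with zero area.

Suppose $k$ holes remain, all mapped to closed geodesics. The case $k=1$ is impossible, and for $k=0,2$ there is a filling of zero area. If $k\ge3$, then $k\le C\lambda$ because $M$ has positive systole. Triangulate with $3k-4$ triangles and one vertex on each boundary circle, and straighten the triangles in hyperbolic space. This keeps the boundary values, and each triangle has area at most $\pi$.

If $CA$ is less than the systole, all the level curves are contractible in $M$. A nonconstant $c_1$ is then homotopic to $c_2$ in $M$, which gives the last claim.
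\end{proof}

We select $\gamma$ by the argument of Ekeland's variational principle \cite{ekeland}.

\begin{lemm}\label{gamma}
For every small $\eta>0$ there is a nonconstant $\gamma\in\cG$, contractible in $N$ and of length $\ell=2\pi\nu$, with the following property. For contractible loops $c$ put
\[
D(c)=d(c,\gamma),\qquad \xi(c)=L(c)-\ell+\frac\eta\nu D(c).
\]
Then $\xi(c)\ge\frac12(L(c)-L(\bar c))\ge0$. Moreover $\nu\to\infty$ as $\eta\to0$.
\end{lemm}
\begin{proof}
By Lemmas \ref{straight}(2) and \ref{area} there is a contractible $c_0\in\cG$ with $d(c_0,\mathrm{pt})>L(c_0)^2/\eta$, since otherwise $\pi_1(N)$ would be quadratic. Up to rotation, $M$ has finitely many closed geodesics of bounded length. So some $\gamma$ minimizes $L(\cdot)+\eta\, d(\cdot,c_0)/L(c_0)$ on $\cG$. Comparison with $c_0$ shows that $\gamma$ is nonconstant and $\ell\le L(c_0)$. The triangle inequality then gives $\xi\ge0$ on $\cG$.

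In particular $\ell\nu\le\eta\,d(\gamma,\mathrm{pt})$, so $\nu\to\infty$ by the same finiteness. For general $c$, Lemma \ref{straight}(1) gives $\xi(c)\ge\xi(\bar c)+(1-C\eta/\nu)(L(c)-L(\bar c))$.
\end{proof}

The corresponding excess of energy is
\begin{equation}\label{zeta}
\zeta(c)=\int|c'|^2-2\pi\nu^2+2\eta D(c)=\int(|c'|-\nu)^2+2\nu\xi(c)\ge0 .
\end{equation}
Lemma \ref{straight}(1) and the inequality $|c'|^2\le(|c'|-\nu)^2+2\nu|c'|$ give
\begin{equation}\label{friction}
\int\chi(c)|c'|+d(c,\bar c)\le C\xi(c),\qquad \int\chi(c)|c'|^2\le C\zeta(c).
\end{equation}

\section{An almost minimizing disc}

Here we find a filling of $\gamma$ that minimizes a uniformly elliptic energy up to a very small error. Write $\DD_r$ for the disc of radius $r$ in $\mathbb C$.

\begin{prop}\label{core}
For every small $\eta$ there are a matrix field $a_0$ on $\DD_1$ with $C^{-1}\le a_0\le C$ and a map $f\in W^{1,2}(\DD_1;N)$ with trace $\gamma$, such that every $g\in W^{1,2}(\DD_2;N)$ satisfies
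\[
E_{a_0}(g,\DD_1)\ge E_{a_0}(f,\DD_1)-C\nu^{-30}-C\int_1^2\Big(\int|\partial_\rho g|^2d\varphi+\zeta(g_\rho)+D(g_\rho)\Big)d\rho ,
\]
where $g_\rho(\varphi)=g(\rho e^{i\varphi})$. The constant $C$ does not depend on $\eta$.
\end{prop}

We first solve a weighted area problem in $N\times\RR$. For a cylinder $g$ with loops $g_t$, the map $(g,t)$ has area $\int\sa(t)\,dt$, where
\[
\sa(t)=\int\big(|\partial_\varphi g|^2+|\partial_tg\wedge\partial_\varphi g|^2\big)^{1/2}d\varphi\ge L(g_t).
\]
Fix a small constant $\ep_0\le1/10$, depending only on $h$.

\begin{lemm}\label{connect}
Let $c$ be a contractible loop.
\begin{enumerate}
\item If $L(c)\ge\ell/2$ and $\xi(c)\le\ep_0$, then $c$ is joined to any rotation of $\bar c$ by a cylinder of height $1/2$ with $\sa\le\ell+C\xi(c)$.
\item In all cases, $c$ is joined to $\gamma$ by a cylinder of height at most $1$ with
\[
\int(\sa-\ell)^+dt\le C(\nu\xi(c)+D(c))+\nu^{-30}.
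\]
\end{enumerate}
\end{lemm}
\begin{proof}
(1) By Lemma \ref{straight}(3), $c$ lifts to the cyclic cover of $M$ determined by $\bar c$. Let $r(\varphi)$ be its distance from the closed geodesic there. The nearest point projection contracts by the factor $1/\cosh r$, so
\[
\int\Big(1-\frac1{\cosh r}\Big)|c'|\le L(c)-L(\bar c)\le2\xi(c).
\]
If $r>2$ somewhere, then $r\ge1$ along an arc of length $1$, which contradicts this bound. Hence $r\le2$ and $\int r^2|c'|\le C\xi(c)$.

Slide each point to its projection in time $1/4$. By convexity $|\partial_\varphi g|\le|c'|$, so
\[
\sa\le\int(1+16r^2)^{1/2}|c'|\le L(c)+C\xi(c)\le\ell+C\xi(c).
\]
In the remaining time, interpolate linearly in the coordinate along the geodesic. During this stage $\sa\le L(c)$.

(2) Compressing a cylinder to a small height makes $\int\sa\,dt$ as close as we like to its area. By Lemma \ref{area} and \eqref{friction}, we can thus pass from $\bar c$ to $\gamma$ at cost $C(D(c)+\xi(c))$. To pass from $c$ to $\bar c$, use (1) if it applies. If it does not, then $L(c)\le C(\nu\xi(c)+D(c))$, because $L(c)\le\ell+\xi(c)$ and $\xi(c)\ge0$. In that case use Lemma \ref{straight}(2).
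\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Let $\beta$ be small and $T$ large, both depending only on $h$. Assume $\eta T$ is small, and put $H=T\nu$. On $\DD_{e^T}$ let $t=\nu\log^+|y|$, so that the annulus $|y|>1$ becomes $[0,H]\times S^1$. Let $w=\beta$ on $\DD_1$ and $w=1+t/H$ on the annulus. For $g\in W^{1,2}(\DD_{e^T};N)$ with trace $\gamma$, put
\[
\cJ(g)=\beta\Area(g|_{\DD_1})+\int_0^Hw\,(\sa-\ell)\,dt=\int w\Jac(g,t)-\text{const}.
\]
Define
\[
\sx(t)=\sa(t)-L(g_t)+\xi(g_t)\ge0,\qquad X(t)=\int_t^H\sx,\qquad Y(t)=\int_t^H(\sa-\ell).
\]
By \eqref{friction}, $\int\chi(g)|\partial_tg\wedge\partial_\varphi g|\,d\varphi\le\sa-L(g_t)+C\xi(g_t)\le C\sx$. Therefore
\begin{equation}\label{drift}
d(g_{t_1},g_{t_2})\le C\int_{t_1}^{t_2}\sx,\qquad D(g_t)\le CX(t).
\end{equation}
Since $\sa-\ell=\sx-\eta D(g_t)/\nu$ and $\eta T$ is small, $Y\ge X/2$. Hence
\begin{equation}\label{tail}
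\int_t^Hw\,(\sa-\ell)=w(t)Y(t)+\frac1H\int_t^HY\ge\frac12X(t).
\end{equation}
In particular $\cJ\ge0$. Fix $g$ with $\cJ(g)\le\inf\cJ+\nu^{-50}$.

\smallskip
\textbf{Step 1: $X(0)\le\nu$.}
Choose $t\in(0,1)$ with $\sx(t)\le X(0)$. Follow $g$ up to height $t$, and then pass to $\bar g_t$ and to $\gamma$ by Lemmas \ref{straight}(2) and \ref{area}. This fills $\gamma$ with area at most $\Area(g|_{\DD_1})+C(\ell+X(0))$. Use this filling on $\DD_1$ and $\gamma(\varphi)$ on the annulus as a competitor. By \eqref{tail}, $X(0)/2\le C\beta(\ell+X(0))+1$. This proves the claim if $\beta$ is small.

\smallskip
\textbf{Step 2: $X(H/4)\le\nu^{-30}$.}
Suppose $X(t)\ge\nu^{-30}$. For a large constant $C_2$ put
\[
l=C_2\sqrt{H/\max\{X(t),1\}},\qquad \vartheta=\min\{\ep_0,X(t)/2\}.
\]
By Step 1, $l\ge4$. We claim that $X(t+l)\le X(t)-\vartheta$, provided $t+l\le H$.

If not, choose $t_1$ in the first quarter and $t_2$ in the last quarter of $[t,t+l]$ with $\sx(t_i)\le4\vartheta/l$. By \eqref{drift} and Step 1, $L(g_{t_i})\ge\ell-C\eta$. By \eqref{drift} and \eqref{friction}, $d(\bar g_{t_1},\bar g_{t_2})\le C\ep_0<d_0$, so these two geodesics agree up to rotation. Using Lemma \ref{connect}(1) twice, replace $g$ on $[t_1,t_2]$ by a cylinder of height $1$. Move the part above $t_2$ down by $t_2-t_1-1\ge l/4$, and fill the top with $\gamma$.

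The new piece contributes at most $C\vartheta/l$ to $\cJ$. The removed piece contributed at least $-C\eta lX(t)/\nu$. The shift lowers $\cJ$ by at least $lY(t_2)/(4H)\ge lX(t)/(16H)$. Since $\eta T$ is small, almost minimality gives
\[
\frac{lX(t)}{32H}\le\frac{C\vartheta}{l}+\nu^{-50}.
\]
After multiplication by $l$, the left side equals $C_2^2\min\{X(t),1\}/32$, and the right side is at most $(C+1)\min\{X(t),1\}$. This is false for large $C_2$, which proves the claim.

Now iterate from $t=0$. For $j\ge0$, lowering $X$ from $2^{j+1}$ to $2^j$ takes at most $C2^j$ steps, each of height at most $C\sqrt{2^{-j}H}$. Lowering it from $1$ to $\nu^{-30}$ takes at most $C\log\nu$ steps of height $C\sqrt H$. The total height is at most $C\sqrt{H\nu}=CH/\sqrt T$, which is less than $H/4$ for large $T$.

\smallskip
\textbf{Step 3: Making the end cylindrical.}
Choose $t_1\in(H/4,H/4+1)$ with $\sx(t_1)\le\nu^{-30}$. As in Step 2, $\bar g_{t_1}$ is a rotation of $\gamma$. Above $t_1$, replace $g$ by the cylinder of Lemma \ref{connect}(1) followed by $\gamma$. By \eqref{tail}, the resulting map $f_0$ satisfies
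\begin{equation}\label{f0}
\cJ(f_0)\le\inf\cJ+C\nu^{-30},\qquad f_0=\gamma(\varphi)\ \text{ for }|y|\ge e^{T/2}.
\end{equation}

\smallskip
\textbf{Step 4: From area to energy.}
We argue as in Morrey's lemma on $\ep$-conformal maps \cite{morrey}. Let $F=(f_0,t)$ and
\[
G=F^*(h+dt^2)+\ep(1+|\nabla F|^2)\mathbf 1_{\{|y|<e^{T/2}\}}|dy|^2 .
\]
This measurable metric has bounded dilatation, and it is conformal to $|dy|^2$ for $|y|>e^{T/2}$. For any $W^{1,2}$ map $g$, put $\cE(g,\rho)=\int_{\DD_\rho}w|dg|_G^2\,dA_G$. We have
\[
(|dg|_G^2+|dt|_G^2)\,dA_G\ge2\Jac(g,t)\,dy,\qquad |df_0|_G^2+|dt|_G^2\le2 .
\]
Also $dA_G\to\Jac F\,dy$ in $L^1$ as $\ep\to0$. So for small $\ep$,
\[
\cE(g,\rho)-\cE(f_0,\rho)\ge2\int_{\DD_\rho}w\,(\Jac(g,t)-\Jac F)-\nu^{-30}.
\]
Let $e^{T/2}\le\rho\le e^{T-1}$, and suppose $c=g|_{\partial\DD_\rho}$ is a loop. Extend $g|_{\DD_\rho}$ by the cylinder of Lemma \ref{connect}(2) and then by $\gamma$. Comparing this extension with \eqref{f0} and using $2\nu\xi\le\zeta$, we get
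\begin{equation}\label{almost}
\cE(g,\rho)-\cE(f_0,\rho)\ge-C\big(\nu^{-30}+\zeta(c)+D(c)\big).
\end{equation}

The measurable Riemann mapping theorem \cite{aim} gives a quasiconformal map $\Phi(y)=y+O(1/y)$ of $\mathbb C$ that is conformal from $G$ to the standard structure. It is univalent on $|y|>e^{T/2}$. By the area theorem there is an absolute constant $R_0$ such that, with $\rho_1=R_0e^{T/2}$, both $|\Phi'-1|$ and $|\Phi-y|/|y|$ are at most $1/100$ for $|y|\ge\rho_1/2$. Cut off $\Phi-y$ in $\rho_1/2<|y|<\rho_1$. The result is a quasiconformal homeomorphism $\Phi_1$ that is the identity outside $\DD_{\rho_1}$ and has dilatation at most $2$ relative to $G$.

Thus $\Phi_1$ carries $\cE(\cdot,\rho_1)$ to an energy $E_{a_0}$ with $\beta/2\le a_0\le4$, and it carries $f_0$ to a map $f$. Take $T$ so large that $2\rho_1\le e^{T-1}$. By \eqref{zeta}, the annulus $\rho_1<|y|<\rho$ contributes at most
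\[
2\int_{\rho_1}^{\rho}\Big(r\int|\partial_rg|^2d\varphi+\frac{\zeta(g|_{\partial\DD_r})}{r}\Big)dr
\]
to the left side of \eqref{almost}. Average over $\rho\in(\rho_1,2\rho_1)$ and rescale $\rho_1$ to $1$.
\end{proof}

\section{Singular sets of dimension close to one}

We now work in $\RR^3=\mathbb C\times\RR$, with coordinates $(y,z)$ and $y=\rho e^{i\varphi}$.

\begin{prop}\label{block}
There are constants $K$ and $\Lambda_0$, depending only on $h$, with the following property. For every large $m\in4\mathbb N$ there are a matrix field $\Lambda_0^{-1}\le a\le\Lambda_0$ on $\RR^3$, a closed geodesic $\gamma$, a map $v\in W^{1,2}_{\rm loc}(\RR^3;N)$ and $\ep_*>0$ such that:
\begin{enumerate}
\item $a=K\,\mathrm{Id}$ and $v=\gamma(\varphi)$ for $\rho\ge1/2$.
\item Let $Z$ be a compact subset of $\{\rho<30\}\setminus\{\rho\le1,\ |z|\ge3\}$. Suppose that $u\in W^{1,2}_{\rm loc}(\RR^3;N)$ equals $v$ outside $Z$, that $E_a(u,Z)\le E_a(v,Z)+\ep_*$, and that $u$ minimizes $E_a$ in $Q_*=\{\rho<\frac12,\ -\frac12<z<\frac32\}$. Then
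\[
\dim_{\cH}(\sing u\cap Q_*)\ge\frac{\log(m/4)}{\log(2m-1)} .
\]
\end{enumerate}
\end{prop}

The proof takes up the rest of this section. The parameters are chosen in the following order: $K$ large, $m$ large, $\delta$ small, $\sigma$ small, $\eta$ small. Then $\gamma,\nu,a_0,f$ come from Sections 3 and 4, and we set
\[
\tau=\nu^{-10},\qquad\ep_*=\nu^{-30},\qquad\lambda=1/(2m-1).
\]
Constants $C_m$ may depend on $m$ as well as on $h$. Let $\gamma_\theta(\varphi)=\gamma(\varphi+\theta/\nu)$ be $\gamma$ shifted by arclength $\theta$. Let $f_\theta,a_\theta$ be the pullbacks of $f,a_0$ by the same rotation.

\subsection*{The coefficients}
Divide $[0,1]$ into $2m-1$ equal intervals. Keep the odd-numbered ones, its $m$ \emph{children}, and remove the interiors of the others, its \emph{gaps}. Repeating this in each child produces a Cantor set $S$ of dimension less than $1$.

Give each interval $J$ of the construction a phase $\theta_J$. We start from $\theta_{[0,1]}=0$; half of the children of $J$ get $\theta_J+\tau$, and the other half get $\theta_J-\tau$. Put $\theta(z)=\theta_J$ on the gaps of $J$, and $\theta(z)=0$ outside $[0,1]$. The two signs will let us correct any rotation of the loop, which matters because $a_0$ is not rotation invariant. The children fill at most $2/3$ of their parent, so
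\begin{equation}\label{phase}
\fint_J|\theta(z)-\theta_J|^2\,dz\le\tau^2\sum_jj^2(2/3)^j\le C\tau^2 .
\end{equation}

Let $b(z)=\sigma\min\{1,\dist(z,S)\}$. The \emph{tubes} are the components of $\{\rho<b(z)\}$. Outside them set $a=K\,\mathrm{Id}$. Inside them, let $a$ be given by the energy density
\[
a_{\theta(z)}(y/b)\,\nabla_yu\cdot\nabla_yu+\Big|\partial_zu+\frac{b'}b\,y\cdot\nabla_yu\Big|^2 .
\]
Since $|b'|\le1$, the ellipticity of $a$ depends only on $h$ and $K$. In terms of $\hat u(y,z)=u(b(z)y,z)$, the energy in the tubes is $\int(E_{a_0}(f,\DD_1)+k_u(z))\,dz$, where
\[
k_u(z)=E_{a_{\theta(z)}}(\hat u(\cdot,z),\DD_1)-E_{a_0}(f,\DD_1)+b^2\int_{\DD_1}|\partial_z\hat u|^2 .
\]

\subsection*{The excess}
We identify rotationally symmetric sets with subsets of the half-plane of points $p=(\rho,z)$, and write $u_p$ for the loop of $u$ at $p$. Let $O=\{\rho>b(z)\}$. Define
\[
\se_u(p)=\rho\int|\nabla_pu|^2d\varphi+\frac{\zeta(u_p)}\rho\ge0 .
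\]
For a box $Q=\{\rho<r,\ z\in I\}$ put
\[
\cX(u,Q)=\int_{Q\cap O}\se_u\,dp+\int_Ik_u^+\,dz .
\]
Also let $Q_J(r)=\{\rho<r,\ \dist(z,J)<r\}$ and $Q_J=Q_J(|J|/2)$. The boxes $Q_J$ of one generation are disjoint, and $Q_{[0,1]}=Q_*$.

\begin{lemm}\label{compare}
Let $Q$ be $Q_J(r)$ with $\lambda|J|\le r\le|J|/2$, or let $Q=\{\rho<30,\ |z|<z_*\}$ with $z_*\ge3$. Let $u,u'\in W^{1,2}(Q;N)$. Suppose that $D(u_p)=0$ near the top side $\{\rho=r\}$ of $Q$, and that $E_a(u,Q)\le E_a(u',Q)+\ep$ with $\ep\ge0$. Then
\[
\cX(u,Q)\le K\cX(u',Q)+\ep+C\nu^{-30}\,|\{z\in I:k_u(z)<0\}| .
\]
\end{lemm}
\begin{proof}
Write $D$ for the function $p\mapsto D(u_p)$. Almost every segment parallel to an axis of the half-plane gives a cylinder. So $D\in W^{1,1}(Q\cap O)$, and by \eqref{friction},
\begin{equation}\label{gradD}
|\nabla D|\le C\int\chi(u)|\nabla_pu||\partial_\varphi u|\,d\varphi\le C\se_u .
\end{equation}
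Integrating down from the top side gives $D(\rho,z)\le C\int_b^r\se_u\,d\rho$. Apply Proposition \ref{core}, rotated and rescaled, to the slices with $k_u(z)<0$. This gives
\begin{equation}\label{kminus}
\int_Ik_u^-\le C\nu^{-30}|\{k_u<0\}|+C_3\int_{Q\cap O}\se_u ,
\end{equation}
where $C_3$ depends only on $h$. We fix $K=2C_3+2$.

Next we need the Hardy inequality
\begin{equation}\label{hardy}
\int_{Q\cap O}\frac D\rho\,dp\le C(m,\sigma)\int_{Q\cap O}|\nabla D|\,dp .
\end{equation}
Regard $S$ as a subset of the axis. For $t\le s$, the $t$-neighborhood of $S$ meets a disc of radius $s$ in area at most $C_mt^2(s/t)^{\dim S}$. Since $\dim S<1$, the measure $\mu=\dist(p,S)^{-1}dp$ gives mass at most $C_ms$ to each such disc. By the Meyers--Ziemer theorem \cite{mz}, $\int|\phi|\,d\mu\le C_m\int|\nabla\phi|$ for compactly supported $\phi\in W^{1,1}(\RR^2)$.

On $O\cap\{|z|<3\}$ we have $\dist(p,S)\le C\rho/\sigma$. The map $(\rho,z)\mapsto(\rho-b(z),z)$ shows that $Q\cap O\cap\{|z|<3\}$ is, up to scale, bi-Lipschitz to a square, with constants depending only on $m$. Since $D$ vanishes on the top side, Poincar\'e's inequality and a Sobolev extension prove \eqref{hardy} on this set. For $|z|>3$ we have $b=\sigma$, and it suffices to integrate in $\rho$.

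The same estimate shows that $\int_{Q\cap O}\rho^{-1}dp<\infty$. Hence, for a finite constant $c_Q$ that does not depend on the map,
\[
E_a(u,Q)=c_Q+K\int_{Q\cap O}\Big(\se_u-\frac{2\eta D}\rho\Big)dp+\int_Ik_u\,dz .
\]
For small $\eta$, \eqref{gradD} and \eqref{hardy} give $2\eta\int D/\rho\le\frac12\int\se_u$. With \eqref{kminus} this yields
\[
E_a(u,Q)\ge c_Q+\cX(u,Q)-C\nu^{-30}|\{k_u<0\}|.
\]
The same identity gives $E_a(u',Q)\le c_Q+K\cX(u',Q)$.
\end{proof}

\subsection*{Inserting the discs}
Suppose a map equals $\gamma_{\alpha(z)}(\varphi)$ on $\{z\in J,\ \rho<\dist(z,S)\}$, where $\alpha\in W^{1,2}(J)$. We modify it on this set. In the tubes we use $f_{\theta(z)}(y/b(z))$, so that $k=0$. On the rest we use $\gamma_{\alpha+\phi(\theta-\alpha)}$, where
\[
\phi=\frac{\log(\dist(z,S)/\rho)}{\log(1/\sigma)},\qquad|\nabla\phi|\le\frac2{\rho\log(1/\sigma)} .
\]
The excess of the new map on this set is at most
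\begin{equation}\label{insert}
C\int_{\{z\in J,\ \rho<\dist(z,S)\}}\rho\,\alpha'(z)^2\,dp+\frac C{\log(1/\sigma)}\int_J|\theta-\alpha|^2dz .
\end{equation}
The new map has finite energy there, and the subset $S$ of the axis is removable for $W^{1,2}$.

We define $v$ by applying this to $\gamma(\varphi)$ with $J=[0,1]$, and by using $f(y/b(z))$ in the two unbounded tubes. Then (1) of Proposition \ref{block} holds. By \eqref{phase}, the total excess of $v$ is at most $C\tau^2/\log(1/\sigma)$.

\subsection*{Passing to the next scale}
Let $u$ be as in Proposition \ref{block}(2). Put $A_J=\{|J|/4<\rho<|J|/3,\ z\in J\}\subset\RR^3$. Call $J$ \emph{good} if
\begin{equation}\label{good}
\cX(u,Q_J)\le\delta^2\tau^2|J|\qquad\text{and}\qquad\fint_{A_J}\dist(u,\gamma_{\theta_J}(\varphi))^2\le4\tau^2 .
\end{equation}

\begin{lemm}\label{next}
A good interval $J$ has at least $m/4$ good children. Moreover, $\dist(u,\gamma_{\theta_J}(\varphi))\le\nu^{-1}$ everywhere on $A_J$.
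\end{lemm}
\begin{proof}
Rescale so that $|J|=1$.

\smallskip
\textbf{Step 1: Regularity away from the axis.}
Let
\[
W=\{\tfrac\lambda8<\rho<\tfrac12,\ \dist(z,J)<\tfrac12\},\qquad W'=\{\tfrac\lambda4<\rho<\tfrac13,\ \dist(z,J)<\tfrac13\}.
\]
The tubes miss $W$, so $u$ minimizes the ordinary energy there. By \eqref{zeta} and \eqref{good}, on $W$ the density $|\nabla u|^2$ is at most $C_m\nu^2$ plus a function of integral at most $2\tau^2$. The normalized energy of $u$ on balls of radius $\nu^{-2}$ in $W$ is therefore at most $C_m\nu^{-2}$. The $\ep$-regularity theorem of \cite{su} gives $|\nabla u|\le C\nu^2$ on a fixed neighborhood of $\overline{W'}$.

Poincar\'e's inequality in $p$, for each $\varphi$, shows that $\dist(u,\gamma_{\theta_J})$ has $L^2(W)$ norm at most $C_m\tau$. Together with the gradient bound this gives
\[
\sup_{W'}\dist(u,\gamma_{\theta_J})\le C_m(\nu^6\tau^2)^{1/5}\le\nu^{-1}.
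\]

So on $W'$ we can write $u$ in Fermi coordinates about the lift of $\gamma$ to hyperbolic space. The foot point has arclength coordinate $\nu\varphi+\psi$, and $\bn$ is the normal vector in a parallel frame. Here $\psi$ is periodic in $\varphi$, and $\bn$ is periodic up to the holonomy. The metric is $\cosh^2|\bn|\,ds^2$ plus the hyperbolic metric in $\bn$. For any map of this form with $|\bn|\le1$ we have $D=0$ and
\[
\zeta=\int\big(\psi_\varphi^2+\sinh^2|\bn|\,(\nu+\psi_\varphi)^2+|\bn_\varphi|^2_{\rm hyp}\big)d\varphi .
\]
Hence, up to absolute constants,
\begin{equation}\label{quad}
\se\asymp\rho\int\big(|\nabla_p\psi|^2+|\nabla_p\bn|^2\big)d\varphi+\frac1\rho\int\big(\psi_\varphi^2+|\bn_\varphi|^2+\nu^2|\bn|^2\big)d\varphi .
\end{equation}

\smallskip
\textbf{Step 2: The phase.}
Let $\alpha_*$ be the mean of $\psi$ on $W'$. By \eqref{quad} and Poincar\'e's inequality,
\begin{equation}\label{close}
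\|\psi-\alpha_*\|_{W^{1,2}(W')}+\|\bn\|_{L^2(W')}\le C_m\delta\tau .
\end{equation}
Since $|\psi-\theta_J|\le\dist(u,\gamma_{\theta_J})$, \eqref{good} gives $|\alpha_*-\theta_J|\le5\tau/2$ for small $\delta$. So one of the numbers $\theta_J\pm\tau$ is within $3\tau/2$ of $\alpha_*$. For a child $J'$ we have $A_{J'}\subset W'$ and $\dist(u,\gamma_{\theta_{J'}})\le|\psi-\theta_{J'}|+|\bn|$. By \eqref{close}, at least $m/2$ children satisfy the second condition in \eqref{good}.

\smallskip
\textbf{Step 3: A competitor.}
Let $F(r)=\cX(u,Q_J(r))$. For almost every $r\in(\lambda,1/4)$, the restriction of $u$ to $\partial Q_J(r)$ is $W^{1,2}$. Also $F'(r)$ is the integral of $\se_u$ over the part in $O$ of the top and the two ends of the rectangle $Q_J(r)$, plus the values of $k_u^+$ at the two ends.

For $p$ in the rectangle, follow the ray from the nearest point of $J$ through $p$, and let $\pi(p)$ be the point where it exits. Put
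\[
\kappa(p)=\min\Big\{1,\ \Big(\frac{2\rho}r-1\Big)^++\frac{2\dist(z,J)}\rho\Big\},\qquad\text{so that }|\nabla\kappa|\le\frac C\rho .
\]
Where $\kappa=1$, let $u'_p=u_{\pi(p)}$. This includes the top and the ends. Where $\kappa<1$, the point $\pi(p)$ lies on the top, which is contained in $W'$. Let $\alpha(z)$ be the mean of $\psi$ over the loop at $(r,z)$. Define $u'_p$ to be the loop with Fermi data
\[
\big(\alpha+\kappa(p)(\psi-\alpha),\ \kappa(p)\bn\big),
\]
where $\alpha,\psi,\bn$ are evaluated at $\pi(p)$.

We estimate $\se_{u'}$ by \eqref{quad}, using Poincar\'e's inequality on the circle for the terms containing $\nabla\kappa$. For $z\in J$ we get $\se_{u'}(p)\le C\se_u(\pi(p))$; note that $u'_p=\gamma_{\alpha(z)}$ when $\rho<r/2$.

In the two squares where $z\notin J$, let $s\in(0,1)$ be the ratio of the $\rho$-coordinates of $p$ and $\pi(p)$. Then $\se_{u'}(p)\le Cs^{-1}\se_u(\pi(p))$, and the area element is $rs\,ds$ times the length element of the boundary. In these squares the tubes are cones with vertices at the ends of $J$, and $\theta$ is constant. So $k_{u'}$ is at most the value of $k_u$ at the corresponding end.

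Finally, insert the discs over $J$. This is possible because $\dist(z,S)\le\lambda/2<r/2$ on $J$. By \eqref{phase}, Step 2 and the trace inequality, $\int_J|\theta-\alpha|^2\le C_m\tau^2$. With \eqref{insert}, we obtain a map $u'$ with the same trace as $u$ and
\[
\cX(u',Q_J(r))\le CrF'(r)+\frac{C_m\tau^2}{\log(1/\sigma)} .
\]

\smallskip
\textbf{Step 4: Decay of the excess.}
Since $u$ is minimizing, Lemma \ref{compare} gives
\[
F(\lambda)\le F(r)\le CrF'(r)+\ep_1,\qquad \ep_1=\frac{C_m\tau^2}{\log(1/\sigma)}+C\nu^{-30},
\]
with $C$ independent of $m$. Divide by $r$ and integrate over $(\lambda,1/4)$. By \eqref{good} and the order in which the parameters are chosen,
\[
F(\lambda)\le\frac{C\delta^2\tau^2}{\log(1/(4\lambda))}+\ep_1\le\frac{\delta^2\tau^2}{20}.
\]
The boxes $Q_{J'}$ of the children are disjoint subsets of $Q_J(\lambda)$, and $|J'|=\lambda$. So at most $1/(20\lambda)\le m/10$ children violate the first condition in \eqref{good}. By Step 2, at least $m/2-m/10\ge m/4$ children are good.
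\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Apply Lemma \ref{compare} to $u$ and $v$ in a box $Q=\{\rho<30,\ |z|<z_*\}$ containing $Z$. Since $k_u=0$ for $|z|\ge3$,
\[
\cX(u,Q)\le\frac{C\tau^2}{\log(1/\sigma)}+C\nu^{-30}\le\delta^2\tau^2 .
\]
Integrating inward from $\rho=30$ gives $\fint_{A_{[0,1]}}\dist(u,\gamma)^2\le C\delta^2\tau^2$. So $[0,1]$ is good.

Starting from it, select $m/4$ good children of each selected interval. By the mass distribution principle, the limit set has dimension at least $\log(m/4)/\log(2m-1)$. Every neighborhood of one of its points contains circles on which $u$ is within $\nu^{-1}$ of a rotation of $\gamma$. The diameter of $\gamma$ is at least the injectivity radius of $N$. Hence all these points are singular.
\end{proof}

\section{A singular set of dimension $n-2$}

We place rescaled copies of the construction of Section 5, with $m\to\infty$, along a narrow cone. Let
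\[
\cC=\{x\in\RR^3:\max(|x_2|,|x_3|)<\omega x_1\},\qquad\cC(s,t)=\cC\cap\{s<x_1<t\},
\]
and let $a_\infty=K\operatorname{diag}(1,1,16)$.

Suppose a map $u$ has constant trace $q$ on the lateral boundary of $\cC$ near $x_1=t$. Let $e(t)$ be the integral of its $a_\infty$-energy density over the slice $x_1=t$. Each of the regions $\cC(t,(1+\omega)t)$ and $\cC((1-\omega)t,t)$ is uniformly bi-Lipschitz to a ball of radius $\omega t$. For almost every $t$, homogeneous extension gives a map on either region that equals $u$ on the slice and $q$ on the rest of the boundary. Its energy is at most an absolute constant times $\omega\,te(t)$. We call it a \emph{cap}, and we fix $\omega\le1/10$ so that caps have energy at most $te(t)/10$.

\begin{proof}[Proof of Theorem \ref{main}(2)]
\textbf{Step 1: Moving one copy into the cone.}
Put
\[
w=x_1-\frac2\omega+ix_2,\qquad y=\frac w{1+iw/10},\qquad\Theta(x)=(y,x_3).
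\]
The open set $\Omega=\{|w-10i|>5\}$ contains $\overline\cC$, and on it $|y|<30$ and $|dy/dw|\le4$. If $|y|\le1$ then $|w|\le10/9$. Hence $\Theta^{-1}(Q_*)\subset\cC$, and $|x_3|<3$ on $\overline\cC\cap\{|y|\le1\}$.

Take $m_j\to\infty$. Let $a,\gamma,v$ and $\ep_j=\ep_*$ be given by Proposition \ref{block} for $m=m_j$. On $\Omega$ let $V_j=v\circ\Theta$. Let $a_j$ be the pullback of $a$ by $\Theta$ where $|y|<1$, and $a_\infty$ elsewhere. Its ellipticity is bounded independently of $j$. Where $|y|>1$, the density of $E_{a_j}$ in the variables $(y,z)$ is
\[
K\big(|\nabla_yu|^2+16|dw/dy|^2|\partial_zu|^2\big)\ge K|\nabla u|^2,
\]
with equality for $v$. Proposition \ref{block} therefore gives the following.
\begin{itemize}
\item[$(*)$] Suppose a map differs from $V_j$ only on a compact subset of $\Omega\setminus\{|y|\le1,\ |x_3|\ge3\}$, its $a_j$-energy there exceeds that of $V_j$ by at most $\ep_j$, and it is minimizing in $\Theta^{-1}(Q_*)$. Then its singular set in $\Theta^{-1}(Q_*)$ has dimension at least $\log(m_j/4)/\log(2m_j-1)$.
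\end{itemize}

The map $V_j$ is smooth near $x=0$. As $w\to\infty$ it tends to a point $q_j$, with $\dist(V_j,q_j)=O(|w|^{-1})$ and $|\nabla V_j|=O(|w|^{-2})$. For large $P$ and any $P'>P$ we make two changes.
\begin{itemize}
\item In $\{|x|<4/P\}$, modify $V_j$ with Lipschitz constant $O(P)$ so that it equals $q_{j+1}$ on $\cC(0,1/P)$.
\item Make it equal to $q_j$ on $\cC(P,P')$. To do so, use normal coordinates at $q_j$ and a cutoff with gradient $O(1/x_1)$, supported where $P/2\le x_1\le2P'$ and $\max(|x_2|,|x_3|)\le2\omega x_1$.
\end{itemize}
Each change alters the energy by $O(1/P)$, uniformly in $P'$. Fix $P=P_j$ so that the total is at most $\ep_j/2$, and call the new map $V_j'$. We may take its restriction to $\cC(0,P_j)$ to be independent of $P'$.

\smallskip
\textbf{Step 2: The minimizer.}
Choose scales $r_j$ that decrease very fast, with $P_1r_1<1$. On $\cC(r_j/P_j,P_jr_j)$ use the coefficients $a_j(x/r_j)$ and the map $V_j'(x/r_j)$. On the rest of $\cC(0,1)$ use $a_\infty$ and the matching constant maps. This defines uniformly elliptic coefficients, whose energy we denote by $E$, and a map $V$. We may assume $E(V,\cC(0,1))\le1$. Let $u$ minimize $E$ on $\cC(0,1)$ among maps with the trace of $V$.

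\smallskip
\textbf{Step 3: Separating the copies.}
On $\cC(P_{j+1}r_{j+1},r_j/P_j)$ the lateral trace of $u$ is $q_{j+1}$. Let $t_*$ be the geometric mean of the two endpoints, and let $F(s)=E(u,\cC(t_*e^{-s},t_*e^s))$. Compare $u$ with two caps separated by a constant map. This gives $F\le F'/10$ for $s\ge1$, up to the value of $s$ at which the endpoints are reached. Hence
\[
F(1)\le e^{10}\Big(\frac{P_jP_{j+1}r_{j+1}}{r_j}\Big)^5\le\min\{\ep_jr_j,\ \ep_{j+1}r_{j+1}\},
\]
provided $r_{j+1}$ was chosen small enough. Pick $t_j\in(t_*/e,et_*)$ with $t_je(t_j)\le F(1)$.

Let $j\ge2$. Each cap at $t_j$ or $t_{j-1}$ has energy at most $\ep_jr_j/10$. Comparing $u$ with $V$, joined to $u$ by two inward caps, gives
\[
E(u,\cC(t_j,t_{j-1}))\le E(V,\cC(t_j,t_{j-1}))+\ep_jr_j/5 .
\]
Now extend $u|_{\cC(t_j,t_{j-1})}$ by two outward caps, and then by $V_j'(x/r_j)$ on the rest of $r_j\Omega$, with $P'$ large. After rescaling, the energy of this map exceeds that of $V_j$ by at most $(\frac15+\frac15+\frac12)\ep_j$. So $(*)$ applies. Letting $j\to\infty$, we find $\dim_{\cH}\sing u\ge1$.

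\smallskip
\textbf{Step 4: Higher dimensions.}
Extend $u$ to $\cC(0,1)\times(0,1)^{n-3}$ independently of the new variables, and extend the coefficients by an identity block. Slicing shows that the extension is minimizing. This domain is bounded and convex, so it is bi-Lipschitz to $B$. A bi-Lipschitz change of variables preserves minimality, uniform ellipticity and Hausdorff dimension. We obtain $u\in\fM_\Lambda$ with $\dim_{\cH}\sing u\ge n-2$, and equality holds by Theorem \ref{shi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\pi_1(N)$ is quadratic, take $\ep=p-2$. By \eqref{rh}, an $L^1_{\rm loc}$ bound on the gradients gives an $L^p_{\rm loc}$ bound, and Theorem \ref{cheng} applies.

If $\pi_1(N)$ is not quadratic, take $u$ from Theorem \ref{main}(2). Cover $B$ by countably many balls whose doubles lie in $B$. Given $\ep>0$, one of these balls meets $\sing u$ in a set of dimension greater than $n-2-\ep$. Rescaling its double to $B$ gives a map in $\fM_\Lambda$ that violates the bound.
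\end{proof}

\end{document}
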